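\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{mteor}{Main Theorem}
\newtheorem*{mcor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\def\C{\mathbb{C}}\def\H{\mathbb{H}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\D{\mathbb{D}}
\def\F{\mathcal{F}}\def\K{\mathcal{K}}\def\m{\mathcal{M}_\Gamma}\def\A{\mathcal{A}}
\def\ba{\mathbf{a}}\def\Cov{Cov_0}
\DeclareMathOperator{\area}{area}\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Mating quadratic maps with the modular group:\\ The Klein combination locus and its boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Klein combination locus $\K$ of the Bullett--Penrose correspondences $\F_a$ is, apart from its root point, a once-punctured topological disc. We give an explicit conformal model for the complement in $\K$ of the modular Mandelbrot set.

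We then prove that all rational rays in this model land, and that cusps are dense: every point of the outer boundary of $\K$ is a limit of boundary parameters at which $\F_a$ is discrete and has an additional parabolic cycle.
\end{abstract}

\section{Introduction}

The $(2:2)$ holomorphic correspondences introduced by Bullett and Penrose in 1994 \cite{BP} belong to both columns of Sullivan's dictionary between rational maps and Kleinian groups. They are the compositions
$$\F_a=J_a\circ \Cov,\qquad a\in\C\setminus\{1\}.$$
Here $J=J_a$ is the M\"obius involution with fixed points $1$ and $a$, and $\Cov$ is the deleted covering correspondence of $Q(z)=z^3-3z$, given by $z^2+zz'+z'^2=3$. The \emph{Klein combination locus} $\K$ consists of the parameters for which $J_a$ and $Q$ have Jordan fundamental domains which together cover $\widehat\C\setminus\{1\}$. For $a\in\K$ the sphere splits into a regular set $\Omega$ and a limit set $\Lambda$.

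Bullett and Lomonaco \cite{BL1,BL3} described the part of $\K$ where $\Lambda$ is connected. This is the \emph{modular Mandelbrot set} $\m$, which has root $a=7$. It consists of matings of parabolic quadratic maps with $PSL(2,\Z)$, and by their work and that of Petersen and Roesch \cite{PR} it is homeomorphic to the Mandelbrot set.

The rest of $\K$ is expected to resemble a deformation space of Kleinian groups. One boundary point was analysed by Bullett and Curtis \cite{BC}. Recently Bullett, Lomonaco, Lobato do Nascimento, Suarez Navarro and Ratis Laude \cite{T} showed that the position of the critical value defines a multivalued analytic map from $\K\setminus\m$ to the upper half-plane $\H$. They used it to tessellate $\K\setminus\m$, and proposed a conjectural picture of $\K$ and its boundary, in which certain boundary points have parabolic cycles. Here we determine the tessellation and the topology of $\K$, and prove that parabolic parameters are dense in the boundary.

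Write $\K^\circ=(\K\cup\{1\})\setminus\{7\}$. Call $\F_a$ \emph{discrete} if some open disc is disjoint from its images under all non-empty alternating words in $J$ and $\Cov$.

\begin{mteor}
The set $\K^\circ$ is a bounded simply connected domain, with the following properties.

(i) $\K^\circ\setminus\m$ is also a simply connected domain. An arc through $a=1$ divides it into an inner part and an outer part. The position of the critical orbit in the quotient of $\Omega$ identifies the inner part conformally with $\{w\in\H:\re w<1/2,\ |w-1|>1\}$, and gives a conformal parametrisation $\ba$ of the outer part by the strip $\{\tau\in\H:1<\re\tau<3\}$.

(ii) For every rational $s=p/q\in(1,3)$ the ray $\ba(s+i\varepsilon)$ lands, as $\varepsilon\to0$, at an algebraic number $a_s\in\partial\K^\circ$. Along the ray a repelling fixed point of $\F_a^q$ has multiplier tending to $1$.

(iii) If $p$ is odd and $|p-2q|\ge3$, then $\F_{a_s}$ is discrete and has a parabolic cycle other than the fixed point $1$.

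(iv) The cusps $a_s$ in (iii) are dense in $\partial\K^\circ$.
\end{mteor}

\begin{mcor}
The boundary of $\K$ consists of the point $1$ and a continuum through $7$, in which discrete correspondences are dense. With countably many exceptions, the correspondences $\F_a$ with $a\in\K\setminus\m$ are all quasiconformally conjugate.
\end{mcor}

Thus $\K^\circ\setminus\m$ is bounded on one side by a Mandelbrot set and on the other by the closure of a Farey family of cusps. We do not prove that $\partial\K^\circ$ is locally connected, nor do we classify the discrete correspondences outside $\overline\K$.

\medskip\noindent\textbf{The Kleinian case.}
The models for (i) and (ii) are the descriptions of one-dimensional deformation spaces, such as that of the Riley slice by Keen and Series \cite{KS}. Part (iv) is the counterpart of McMullen's theorem that cusps are dense in a Bers boundary \cite{Mc}, extended to Schottky spaces in \cite{CCHS}. From McMullen we take the idea of bounding the speed of a pinching deformation by the mass of the thin part. His bound comes from Margulis tubes in a hyperbolic $3$-manifold. The branches of $\F_a$ are not M\"obius transformations, and their branch points accumulate on the limit set, so we need a different argument.

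\medskip\noindent\textbf{Strategy of proof and layout of paper.}
For generic $a\in\K\setminus\m$ the quotient of $\Omega$ is a sphere with four marked points. In Section \ref{family} we observe that a generic grand orbit is a trivalent tree, on which the fundamental group of this surface acts. In Section \ref{deform} we use this action to compute the quasiconformal deformation space, as a quotient of the Farey tessellation. In Section \ref{disc} we fill in its punctures and prove that $\K^\circ$ is a disc.

Section \ref{boundary} concerns the boundary. The main estimate, Proposition \ref{area}, bounds the area of the thin part with a loss which is polynomial in $q$. An average over many rays then absorbs this loss.

\section{The family $\F_a$}\label{family}

\subsection{Klein curves}

The critical points of $Q$ are $1,-1,\infty$, and $Q(1)=Q(-2)=-2$, $Q(-1)=Q(2)=2$. The branch of $\F_a$ fixing $1$ is the germ
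$$P(1+\zeta)=1+\zeta+b\zeta^2+\dots,\qquad b=\frac{a-7}{3(a-1)}.$$
For $a\neq7$ its \emph{axis} is the line $b\zeta\in\R$. A \emph{Klein curve} is a piecewise smooth $J$-invariant Jordan curve $\gamma$ through $1$, which is $C^1$ near $1$ and transverse there to the axis, and satisfies $\gamma\cap\Cov(\gamma)=\{1\}$.

Let $U$ be the bounded complementary disc of $\gamma$, and $V=J(U)$ the other. As $Q$ is injective on $\gamma$, it is injective on $\overline U$. Hence
\begin{equation}\label{pp}
\F_a(\overline U)\subset U\cup\{1\},\qquad \F_a(U)\subset U,\qquad \F_a^{-1}(\overline V)\subset\overline V.
\end{equation}
We use the usual smoothness and transversality conventions for fundamental domains (\cite{BL1}, \cite[\S2]{T}). Then a parameter $a\ne7$ is in $\K$ if and only if it has a Klein curve. Indeed $V$ is the fundamental domain for $J$. One for $Q$ is obtained by lifting the complement of an arc from $-2$ to $\infty$ outside $Q(\overline U)$, passing on the appropriate side of the critical value $2$.

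\begin{lemma}\label{open}
$\K\setminus\{7\}$ is open, and $\K$ is bounded.
\end{lemma}
\begin{proof}
For $a'$ near $a$, move $\gamma$ by a M\"obius map near the identity conjugating $J_a$ to $J_{a'}$. Away from $1$ the condition on $\Cov(\gamma)$ is open. Near $1$ it says that $P(z)\notin\gamma$ for $z\in\gamma\setminus\{1\}$. This holds in a uniform neighbourhood of $1$, because $P(z)-z\sim b(z-1)^2$ is transverse to $\gamma$.

As $a\to\infty$ we have $J_a(z)\to2-z$. So for $R$ large, and then $a$ large, $U$ would carry nearly half of the measure $|Q'|^2dA$ of the disc $|z|<R$. But $Q$ has degree $3$ and is injective on $U$, so the proportion is at most $1/3+o(1)$.
\end{proof}

The fixed points of $\F_a$ are the roots of a quartic. Putting $S=z+J(z)$ and using $2zJ(z)=(a+1)S-2a$, the equation becomes $(S-2)(2S-a+3)=0$, with $zJ(z)=S^2-3$. So besides the double point $1$ there are two fixed points, exchanged by $J$. They are simple unless $a\in\{-1,7\}$, and they are complex conjugate for real $a<-1$.

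\begin{lemma}\label{half}
Let $\psi$ be univalent on an upper half-plane, omit $1$ and $\infty$, and satisfy $\psi(w+1)\in\F_a(\psi(w))$. As $\im w\to\infty$, $\psi(w)$ tends to a multiple fixed point, which is $1$ unless $a=-1$. If it is $1$ and $a\neq7$, then a path going to $i\infty$ with tangent tending to the vertical is sent to an arc which is $C^1$ up to $1$ and orthogonal there to the axis.
\end{lemma}
\begin{proof}
By Koebe's theorem the spherical distance from $\psi(w)$ to $\psi(w+1)$ tends to $0$. The cluster set is therefore a connected set of fixed points, so is a point $z_0$. By Koebe again, $(\psi(w+1)-z_0)/(\psi(w)-z_0)\to1$, so $z_0$ is multiple. If $z_0=1$ and $b\ne0$, then $\psi'(w)\sim\psi(w+1)-\psi(w)\sim b(\psi(w)-1)^2$. Along the path this gives $\psi-1\sim-1/(bw)$ and $\psi'\sim1/(bw^2)$.
\end{proof}

\subsection{The quotient surface}\label{quot}

Given a Klein curve, put $T=\widehat\C\setminus Q(U)$ and, as in \cite{BLLM},
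$$\sigma=Q\circ J\circ(Q|_{\overline U})^{-1}:Q(\overline U)\to\widehat\C.$$
The regular set $\Omega$ consists of the $z$ for which the $\sigma$-orbit of $Q(z)$ reaches $T\setminus\{-2\}$. We call the number of steps required the \emph{depth} of $Q(z)$. We use the following facts from \cite{BL1,BL3}; see also \cite[\S2]{T}.
\begin{itemize}
\item $\Omega$ does not depend on the Klein curve. For $a\in\K$ we have $-1\notin\Omega$ if and only if $a\in\m$. The set $\m$ is a continuum, and $\m\setminus\{7\}\subset\D(4,3)\subset\K$.
\item The space of grand orbits in $\Omega$ is $T\setminus\{-2\}$ with its boundary glued by $\sigma$, and is conformally a plane. We normalise the projection $\pi:\Omega\to\C$ by $\pi(a)=0$ and $\pi(\infty)=1$.
\item By transversality and Fatou coordinates, the two ends of $\gamma$ at $1$ lie in two conformal half-planes in $\Omega$, exchanged by $J$. We call them the \emph{sepals}. On each, $\pi$ is the universal covering of a punctured neighbourhood of $\infty$, with deck group generated by $P$.
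\end{itemize}
The map $\pi$ is a branched covering. Indeed, over a small disc one component is mapped properly, and all the others are obtained from it by applying $J$ and $\Cov$.

For $a\in\K\setminus\m$ set $v=v(a)=\pi(-1)$, and let
$$\K^*=\{a\in\K\setminus\m:\ v(a)\ne0,1\}.$$
The point $a=3/2$ is in $\K^*$: for the round Klein curve with diameter $[1,3/2]$ the critical value $2$ lies in $\mathring T$. Hence for each word, the algebraic condition that it relate $-1$ to $a$ or to $\infty$ has only finitely many solutions. So $(\K\setminus\m)\setminus\K^*$ is countable.

Suppose that $2\in\mathring T$. Then $Q^{-1}(Q(\overline U))$ is the union of three closed discs $\overline U_0=\overline U$, $\overline U_1$ and $\overline U_2$. The first two meet at $1$, and the third contains $-2$ and is disjoint from them. Their complement is an annulus $\A=Q^{-1}(\mathring T)$, which contains $-1$, $2$ and $\infty$. There are two univalent branches $g_i:\overline V\to\overline U_i$ of $\F_a^{-1}$, for $i=1,2$. For a word $w=i_1\dots i_n$ write $g_w=g_{i_1}\circ\dots\circ g_{i_n}$. The \emph{tiles} $g_w(\A)$ and $Jg_w(\A)$ are the components of the preimage of the complement of the arc $\pi(\gamma\setminus\{1\})$.

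\subsection{The tree}

Let $a\in\K^*$. To a point of $\C\setminus\{0,1,v\}$ we associate a graph. Its edges are the pairs $\{z,Jz\}$ in the fibre of $\pi$, and the edge $\{z,Jz\}$ joins the vertices $Q(z)$ and $Q(Jz)$. Every vertex has valence $3$. For a fibre which misses $\gamma$, the edges are exactly those joining a vertex outside $T$ to its image under $\sigma$. So the graph is a tree, rooted at its unique vertex in $T$.

Path lifting preserves the graph structure. Hence $\pi_1(\C\setminus\{0,1,v\})$ acts on this tree by automorphisms. We give each edge length $1$.

\begin{prop}\label{mon}
Let $x,y,t$ be the automorphisms given by simple loops around $1,0,v$ respectively.

(i) $x$ has order $3$. It fixes a vertex $o$ and permutes the edges at $o$ cyclically.

(ii) $y$ has order $2$. It reverses an edge $e$, and so fixes only the midpoint $m$ of $e$.

(iii) $t$ has order $2$. It exchanges two of the branches at a vertex $u$, and fixes the third pointwise.

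(iv) A loop around $\infty$ acts as a translation of length $1$. Over a point near $\infty$, its axis consists of the edges lying in the sepals.
\end{prop}
\begin{proof}
The critical points of $\sigma$ are $Q(J\infty)$ and $Q(J(-1))$. Since $v\neq0,1$, the local degree of $\pi$ is $3$ at every point over $1$, and $2$ at every point over $0$. Looking near $z=\infty$ and $z=a$ gives (i) and (ii).

Over a point near $v$, let $u$ be the vertex near $2$. The two edges with $z$ near $-1$ lead from $u$ away from the root, and $t$ exchanges them. The local degree over $v$ is $2$ on these two branches and $1$ elsewhere, which gives (iii).

For $z$ in a sepal, the edges $\{P^nz,JP^nz\}$ form a line, which the loop around $\infty$ shifts by one step.
\end{proof}

Call a loop \emph{elliptic} if it fixes a point of the tree. We use a standard fact \cite{CM}. The product of two elliptic automorphisms is elliptic if their fixed sets meet. Otherwise it is a translation whose axis contains the segment joining these sets.

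\begin{lemma}\label{arc}
Let $\eta$ be a smooth arc in $\widehat\C$ from $0$ to $\infty$ avoiding $1$ and $v$. Choose $x$ and $t$ disjoint from $\eta$, so that $xt$ is a simple loop surrounding $\eta$ and $xty$ is a loop around $\infty$. Then $xt$ is elliptic if and only if the lift of $\eta$ through $a$, together with $1$, is a Klein curve. In that case $o$ is an end of $e$, and $d(u,o)$ is the depth of the critical value $2$.
\end{lemma}
\begin{proof}
If $xt$ is elliptic, then $e$ lies on the axis of $xty$. So the two ends of the lift lie in the sepals. By Lemma \ref{half} and the symmetry $J$, the lift closes up to a curve which is $C^1$ at $1$ and transverse to the axis. Two distinct points of the lift in the same fibre have the form $z,Jz$, and $Q(z)\ne Q(Jz)$ since a tree has no loops. Also the lift avoids $\pm1,-2,\infty$. So we have a Klein curve.

For a Klein curve, $\mathring T$ projects homeomorphically to the complement of $\eta$. Thus $x$ and $t$ fix the root, which must be $o$. This gives the converse and the last statement.
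\end{proof}

Any Klein curve can be perturbed so that its projection avoids $v$. Hence every $a\in\K^*$ has an elliptic simple loop separating $\{1,v\}$ from $\{0,\infty\}$.

\section{The deformation}\label{deform}

\subsection{Teichm\"uller space}

Fix $a\in\K^*$, and let $\mu$ be a Beltrami form on $\C$. Extend $\pi^*\mu$ by zero on $\Lambda$, and integrate it by a homeomorphism $\Phi$ fixing $1,-1,\infty$. Then $\Phi$ preserves $\Cov$ and conjugates $\F_a$ to $\F_{a_\mu}$, where $a_\mu=\Phi(a)$. We have $a_\mu\ne7$, since the number of petals at $1$ is unchanged.

Let $\chi$ integrate $\mu$ and fix $0,1,\infty$. Then $\chi\circ\pi\circ\Phi^{-1}$ is a holomorphic branched covering on $\Phi(\Omega)$, with sepals, and with the same action on the tree. The proof of Lemma \ref{arc} provides a Klein curve with this quotient map. Thus $a_\mu\in\K^*$ and $v(a_\mu)=\chi(v(a))$.

Identify the marked sphere with the quotient of the $(X,Y)$-plane by the half-turns about points of $\Z^2$. The points $(0,0),(0,1),(1,0),(1,1)$ represent $\infty,0,1,v$ respectively. The complex coordinate $Y-X\tau$ identifies the Teichm\"uller space with $\H$. The position of $v$ is then a universal covering $\lambda:\H\to\C\setminus\{0,1\}$, with deck group $\Gamma(2)$.

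The affine deformations give a holomorphic map $\ba:\H\to\K^*$ with $v\circ\ba=\lambda$. Consequently its image is open, $v$ is locally univalent there, and $\ba$ identifies the image with $\H/G$ for a subgroup $G<\Gamma(2)$. Images coming from different base points are equal or disjoint, so they are the components of $\K^*$. The map $\mu\mapsto a_\mu$ is continuous, so by uniqueness of lifts $a_\mu=\ba([\mu])$ for every $\mu$.

Essential simple closed curves correspond to slopes $p/q$, the vertices of the Farey tessellation. They have three types:
\begin{itemize}
\item type $A$ surrounds $\{1,v\}$ ($q$ even);
\item type $B$ surrounds $\{0,v\}$ ($p$ even);
\item type $C$ surrounds $\{0,1\}$ ($p$ and $q$ odd).
\end{itemize}
Each Farey triangle has a vertex of each type. The stabiliser of a slope $s$ in $\Gamma(2)$ is generated by the Dehn twist $D_s$. The tree and the action on it are determined by the correspondence, so $G$ preserves all conjugacy invariants of a slope. In particular it preserves the translation length $\ell(s)$.

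\subsection{Elliptic slopes}

Given Farey neighbours of types $A$ and $B$, choose generators so that they are represented by $xt$ and $ty$. The twist $D_A$ conjugates $x$ and $t$ by $xt$, and runs through the neighbours of $A$ of type $B$. Likewise $D_B$ conjugates $t$ and $y$ by $ty$. Define the \emph{level} of an elliptic slope to be $d(u,o)$ for type $A$, and $d(u,m)$ for type $B$. In the next lemma `neighbour' excludes type $C$.

\begin{lemma}\label{local}
(i) If $A$ is elliptic of level $h>0$, then $D_A^3\in G$. All neighbours of $A$ are elliptic. Of any three consecutive ones, one has level $h-\frac12$ and two have level $h+\frac12$.

(ii) If $B$ is elliptic of level $h$ and has an elliptic neighbour, then $D_B^2\in G$. All neighbours of $B$ are elliptic, of levels alternately $h-\frac12$ and $h+\frac12$.

(iii) If $A$ is elliptic of level $0$, then $D_A^2\in G$. Its neighbours are alternately elliptic of level $\frac12$, and non-elliptic.
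\end{lemma}
\begin{proof}
(i) Here $t$ fixes $o\ne u$, so it fixes the three edges at $o$ and is supported in one branch at $o$. The three conjugates $x^ktx^{-k}$ commute. Hence $\langle x,t\rangle$ is finite, $(xt)^3$ is central in it, and $D_A^k$ replaces $t$ by $x^ktx^{-k}$. Each of these fixes $e$, and exactly one of the vertices $x^ku$ lies in the branch containing $e$.

(ii) Here $t$ fixes $e$, and $o$ is an end of $e$ by Lemma \ref{arc}. The elements $t$ and $yty$ are supported on opposite sides of $e$, and both fix $o$. Hence $\langle t,y\rangle$ is finite, $(ty)^2$ is central in it, and $D_B$ replaces $t$ by $yty$, and $u$ by $yu$.

(iii) Here $2\in\mathring T$. Every tile is a copy of $\A$, so $\langle x,t\rangle$ is the symmetric group on the edges at $o$. The transposition $xt$ moves $e$, since $xty$ is not elliptic. The twist $D_A$ exchanges the other two transpositions, and exactly one of them fixes $e$.

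It remains to show that the stated powers lie in $G$. In each case the power leaves the action on the tree unchanged. Represent it by a quasiconformal map $\omega$ supported on a closed disc containing the two marked points concerned. Then $\omega$ has a lift to $\Omega$ which commutes with $J$ and $\Cov$, and which is the identity outside the preimage of this disc. The components of that preimage are compact, because the groups above are finite.

Extend the lift by the identity on $\Lambda$. The result is the pointwise limit of the uniformly quasiconformal maps obtained by using only finitely many components, so it is quasiconformal. It conjugates $\F_a$ to itself. Thus $a_\mu=a$ for the Beltrami form $\mu$ of $\omega$, as required.
\end{proof}

Starting from an elliptic slope of type $A$ and descending in level, we reach one of level $0$. \emph{From now on we choose the marking so that this slope is $\infty$, and so that $0$ is elliptic.} Then $\tau\mapsto\tau+4$ lies in $G$, and the slope $2$ is not elliptic. Let $\gamma$ be the Klein curve over the arc $X=0$. It has $2\in\mathring T$, and we use the notation of Section \ref{quot}.

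\subsection{Slopes between $1$ and $3$}\label{outer}

Let $s=p/q\in[1,3]$, and let $\alpha$ be the closed curve $qY-pX\in\Z+\frac12$. The disc $T$ is the band $0\le X\le2$ modulo half-turns about the points $(1,k)$. The curve $\alpha$ crosses it in $q$ arcs. Parametrise $\gamma\setminus\{1\}$ by $Y\in(0,2)$, and let $N_s\subset\gamma$ be the set of $2q$ points over $\alpha$, namely those with $qY\in\Z+\frac12$.

\begin{lemma}\label{itin}
The lift of $\alpha$ which enters $\A$ at $Y\in N_s$ leaves it at $g_i(Y')$, where $Y'=Y+2s \bmod 2$ and $i=i(Y)\in\{1,2\}$. We have $i(Y)=1$ exactly on an interval of length $|s-2|$ with ends in $\frac1q\Z$.
\end{lemma}
\begin{proof}
Label the sheets of $Q$ over $\partial T\setminus\{-2\}$ by the discs $U_0,U_1,U_2$. The edge $e$ corresponds to the label $0$, and a loop following $\partial T$ acts as $(01)$.

Our arc runs from $(0,Y)$ to $(2,Y+2s)$. Put $n=\lfloor s+Y/2\rfloor\in\{1,2,3\}$. The arc crosses $X=1$ at distance less than $1$ from $(1,n+1)$, and the half-turn about this point carries its end into the segment $\{0\}\times(0,2)$. So, sliding its ends along $\partial T\setminus\{-2\}$, it is homotopic to a loop around the marked point $(1,n+1)$, reached from $(0,1)$ along a segment of slope $n$.

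If $n=2$, this is the loop $t$ belonging to the non-elliptic slope $2$. By the proof of Lemma \ref{local}(iii) it moves the label $0$ and differs from $(01)$, so it is $(02)$.

If $n$ is odd, the loop goes around $1$ and acts as a $3$-cycle. The direction of the cycle depends on whether the arc passes above or below $(1,n+1)$. For $s<2$ these two cases occur on the intervals $(0,2-s)$ and $(2-s,4-2s)$. For $s>2$ they occur on $(6-2s,4-s)$ and $(4-s,2)$. In each pair, one interval gives $i=1$ and the other gives $i=2$.
\end{proof}

Thus a lift of $\alpha$ which enters $g_w(V)$ at $g_w(Y)$ \emph{descends} for ever, through the tiles $g_w(\A),\ g_{wi_0}(\A),\ g_{wi_0i_1}(\A),\dots$, where $i_k=i(Y+2ks)$. We call the word $i_0\dots i_{q-1}$ the \emph{itinerary} of $Y$. The depth increases by $q$ on each circuit of $\alpha$, so
\begin{equation}\label{len}
\ell(p/q)=q\qquad\text{for }1\le p/q\le3.
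\end{equation}
If $1<s<3$, every itinerary contains the letter $2$, since $|s-2|<1$.

\subsection{The quotient of the Farey tessellation}

Consider the edges of type $AB$ which can be reached from $\infty$ along $AB$-edges with elliptic ends. Call a Farey triangle \emph{inner} if it has such an edge.

\begin{prop}\label{model}
When its punctures are filled in, $\H/G$ is a disc. It is the union of the image of the inner triangles and an embedded copy of the strip $\{1\le\re\tau\le3\}$. The punctures are the vertices of types $A$ and $B$ of the inner triangles.
\end{prop}
\begin{proof}
The edges just considered project to a connected graph in the filled surface. The group $G$ preserves levels. So by Lemma \ref{local}, vertices of positive level have valence exactly $3$ (type $A$) or $2$ (type $B$), and each has exactly one edge to a lower level. Vertices of level $0$ have valence $1$. Along a path without backtracking the level has no interior local maximum. Hence the graph is a tree, with only one vertex of level $0$.

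Each edge of this tree carries two triangles. Their union retracts to the tree, so it is a disc. By Lemma \ref{local}, its only free sides are the two geodesics $\re\tau=\pm1$, joined at the vertex of level $0$. Modulo $\tau\mapsto\tau+4$, these are the sides of the strip. So the two pieces cover the surface.

By (\ref{len}), the only triangles of the strip with an elliptic vertex are $(\infty,1,2)$ and $(\infty,2,3)$, and these have just one. So no triangle of the strip is equivalent to an inner triangle.

Every other triangle of the strip has a parent, lying across the side opposite its vertex of largest $\ell$. An element of $G$ which carries one triangle of the strip to another therefore carries parent to parent. By induction it fixes both $\infty$ and $2$, and is the identity. Hence the strip embeds, and the surface consists of two discs glued along an arc.
\end{proof}

Let $j:\H\to\C$ be the modular function, normalised by $j(i)=0$ and $j(e^{\pi i/3})=1$. The inner piece and the region $\{\re w<1/2,\ |w-1|>1\}$ are tessellated in the same pattern, with the vertex of level $0$ corresponding to $e^{\pi i/3}$. Matching triangles by $j^{-1}\circ v$ gives a conformal isomorphism between them; compare the map constructed in \cite{T}.

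\section{The locus $\K^\circ$ is a disc}\label{disc}

Since $\K$ is bounded, the embedding of $\H/G$ in the $a$-plane extends univalently across the punctures. We must locate their images.

\begin{lemma}\label{one}
The puncture of level $0$ is $a=1$, and no puncture is $a=-1$. The set $\K^*$ is connected.
\end{lemma}
\begin{proof}
As $\im\tau\to\infty$, the modulus of the flat cylinder of slope $\infty$ tends to infinity. This cylinder has a lift of degree $2$ in $\A$ which surrounds $\overline U_0\cup\overline U_1$, and so separates $\{1,a\}$ from $\{-1,\infty\}$. Hence $a\to1$. Thus every component of $\K^*$ contains a punctured neighbourhood of $1$, and there is only one component.

For $a\in\K^*$ the branch $g_2$ has an attracting fixed point. So the two fixed points other than $1$ are not neutral. For real $a<-1$ their multipliers are both conjugate and inverse to each other, so have modulus $1$. Hence $(-\infty,-1)$ misses $\K^*$, and $-1$ is not a puncture.
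\end{proof}

\begin{lemma}\label{limit}
Let $a_n\to a\ne\pm1$, where each $a_n$ lies in the interior of an inner triangle. Suppose either that the levels of these triangles tend to infinity, or that $v(a_n)$ tends to $0$ or $1$. Then $a\in\K$.
\end{lemma}
\begin{proof}
We may assume $a\neq7$. In the interior of a Farey triangle $v$ is not real, and the slopes of types $A$ and $B$ surround the intervals $[-\infty,0]$ and $[1,\infty]$ respectively. By Lemma \ref{arc}, the arc $\eta=[-\infty,0]$ lifts to a Klein curve for $a_n$.

Let $E\subset\H$ be the component of $j^{-1}\{\re z<1/2\}$ containing the imaginary axis. It is a double cover of this half-plane, branched at $0$. So is the component of $\pi^{-1}\{\re z<1/2\}$ containing $a_n$, because $t$ fixes $e$. We obtain a univalent map $\psi_n:E\to\Omega$ with
$$\pi\circ\psi_n=j,\qquad \psi_n(i)=a_n,\qquad \psi_n(-1/w)=J\psi_n(w).$$
The map $Q\circ\psi_n$ is also univalent, since $Q(z)=Q(Jz)$ holds in $\Omega$ only for $z=a_n$.

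Continue $\psi_n$ as a lift of $j$ to $\{\im w>2,\ |\re w|<k_n\}$. This is possible with $k_n\to\infty$. If $v(a_n)$ tends to $0$ or $1$, then $j$ omits $v(a_n)$ on this region. In the other case the continuation reaches depth at most $k_n+2$, whereas the critical points of $\pi$ over $v$ have depth at least the level of the vertex of type $A$.

The continuation runs into a sepal. So, for one of the two choices of $\psi_n$, we have $\psi_n(w+1)\in\F_{a_n}(\psi_n(w))$. For generic $w$ the points $\psi_n(w+k)$ follow a line in the tree, so the continuation is univalent.

All these maps omit $1,-2,\infty$. Let $\psi$ be a limit. If $\psi$ were constant we would have $a\in\F_a(a)$, which means $a=\pm1$. So by Hurwitz's theorem $\psi$ omits $1,-2,\infty$, it is univalent on $\{\im w>2\}$, and $Q\circ\psi$ is univalent on $E$. By Lemma \ref{half}, $\psi(i\R_+)\cup\{1\}$ is a Klein curve for $a$.
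\end{proof}

\begin{prop}\label{sc}
$\K^\circ\setminus\m$ is the filled surface of Proposition \ref{model}, and $\K^\circ$ is a simply connected domain.
\end{prop}
\begin{proof}
Let $\mathcal S\subset\C$ be the filled surface. By the last two lemmas its punctures lie in $\K\cup\{1\}$. They are not in $\m$, which has no isolated points. So $\mathcal S\subset\K^\circ\setminus\m$. The latter set is open, and differs from $\mathcal S$ by a countable set. Since $\widehat\C\setminus\mathcal S$ is a non-degenerate continuum, this difference is empty.

The closed sets $\m$ and $\widehat\C\setminus\K^\circ$ meet only at $7$, and their union $\widehat\C\setminus\mathcal S$ is connected. Hence $\widehat\C\setminus\K^\circ$ is connected. Finally $\K^\circ=\mathcal S\cup\D(4,3)$ is open and connected.
\end{proof}

This proves the first assertion and part (i) of the Main Theorem.

\section{The boundary of $\K^\circ$}\label{boundary}

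Throughout this section $s=p/q\in(1,3)$ and $\tau=s+i\varepsilon$. The curves of slope $s$ fill a flat cylinder with core $\alpha$, of circumference $2q\varepsilon$ and width $1/q$. The letter $C$ denotes absolute constants.

\subsection{Rational rays land}

Let $w$ be the itinerary of a point $Y\in N_s$, and let $L$ be the lift of $\alpha$ through $Y$. Since $w$ contains the letter $2$, the branch $g_w$ maps $V$ into a compact subset of $V$. So it has an attracting fixed point $z_s$. Let $\rho$ be the inverse of its multiplier.

\begin{prop}\label{land}
As $\varepsilon\to0$ we have $\rho\to1$, and $\ba(s+i\varepsilon)$ converges to an algebraic number $a_s\in\partial\K^\circ$.
\end{prop}
\begin{proof}
Let $S\supset L$ be the lift of the cylinder. The branch $g_w$ translates the descending half of $S$ in $V$ by one period. So the cylinder embeds essentially in the quotient torus at $z_s$. The length-area argument of the Yoccoz inequality \cite{H} gives $|\log\rho|\le4\pi q^2\varepsilon$ for a suitable branch of the logarithm.

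The parameter and the cycle of $z_s$ move on an irreducible algebraic curve defined over $\overline{\mathbb Q}$. On this curve $\rho$ is a non-constant rational function, so it takes the value $1$ at finitely many points. Hence the ray converges to an algebraic number $a_s$. By Lemma \ref{one} and Proposition \ref{model}, $a_s\neq1$.

Suppose that $a_s\in\K\setminus\{7\}$, and take the Klein curves $\gamma_a$ of Lemma \ref{open} for $a$ near $a_s$. One end of $L$ is $z_s$, a limit of preimages of $1$. The other end is the image under $J$ of such a point. Both ends are in $\Lambda\setminus\{1\}$, so by (\ref{pp}) they lie on opposite sides of $\gamma_a$.

Take $z\in L\cap\gamma_a$, and the period of $L$ which joins $z$ to a point of $\F_a^q(z)$. Its hyperbolic length in $S$ tends to $0$. Since $S$ omits $1$ and $\infty$, its diameter is $o(|z-1|)$, by Koebe's theorem. In the limit we obtain a cycle meeting $\gamma_{a_s}$, which by (\ref{pp}) is the fixed point $1$.

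So for small $\varepsilon$ the translation along $L$ is given near $z$ by the germ $P^q$. By transversality the period lies in an attracting petal of $P$. Therefore $L$ converges to $1$, a contradiction.
\end{proof}

This proves part (ii) of the Main Theorem.

\subsection{The area of the thin part}

Call $s$ \emph{admissible} if $p$ is odd and $|p-2q|\ge3$.

\begin{lemma}\label{distinct}
If $s$ is admissible, the $2q$ points of $N_s$ have distinct itineraries.
\end{lemma}
\begin{proof}
The rotation $Y\mapsto Y+2s$ has two interlaced orbits in $N_s$, of $q$ points each. The interval of Lemma \ref{itin} contains $|p-2q|$ consecutive points of $N_s$. This number is odd, so the letter $1$ occurs a different number of times in the two orbits. In each orbit it occurs on a non-empty proper arc of consecutive points, and no non-trivial rotation preserves such an arc.
\end{proof}

Rescale the flat metric by $1/\varepsilon$. Each lift $S$ of the cylinder is then the image of a conformal map
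$$\phi_S:\Sigma=\{0<\re\zeta<W\}\to S,\qquad W=\frac1{q\varepsilon}.$$
The lifts of the marked points lie on $\partial\Sigma$, at integer heights. Each passage through a tile has height $2$. The \emph{thin part} $\Theta$ is the union, over all $S$, of the images of the middle third of $\Sigma$.

\begin{prop}\label{area}
There is an absolute constant $\kappa>0$ with the following property. Let $s$ be admissible and $W\ge100q$. Let $c\in\{\pm1,\pm2\}$ and $r>0$. Then, in the spherical metric of the coordinate $(z-c)/r$,
$$\area(\Theta)\le Cq^4W^{-\kappa}.$$
\end{prop}
\begin{proof}
All lengths and areas are taken in this metric, in which $c$ and $\infty$ are antipodal. If $\phi$ is univalent on $\D(\zeta,R)$ and omits $c$ and $\infty$, then Koebe's theorem bounds its spherical derivative:
\begin{equation}\label{koebe}
R^2\phi^\#(\zeta)^2\le C\area\phi(\D(\zeta,R)).
\end{equation}

The idea is to enclose the middle of each strip by short closed curves. For this we need short paths which join the two sides of the strip around the outside.

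\smallskip\noindent\emph{Step 1: loops and crossings.}
The core of each strip has an \emph{apex}, from which both halves descend. The apex is either a point of $\gamma$, or the midpoint of a passage joining the inner boundary of a tile to itself. We place it at $\zeta=W/2$.

The curve $X=1/2$ has a lift $\beta\subset\A$ of degree one, surrounding $\overline U_2$. By a \emph{loop} we mean one of the curves $g_w(\beta)$ or $Jg_w(\beta)$. If $w$ is non-empty, the disc bounded by the loop contains neither $c$ nor $\infty$. Each loop is the union of $2q$ \emph{crossings}. A crossing is the image under some $\phi_S$ of a horizontal segment across $\Sigma$, at half-integer height.

Just after crossing $g_w(\beta)$, the core of the strip enters $g_{w2}(V)$ at a point $g_{w2}(Y)$. This matches the crossings of the loop with the points $Y\in N_s$. Call a crossing \emph{remote} if at least $q$ complete passages through tiles lie between the apex and this entry point. Make the same definition for $Jg_w(\beta)$. We observe:

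(a) Each strip has at most $2q$ crossings which are not remote.

(b) Beyond height $\pm(2q+1)$, each strip has a remote crossing in every interval of heights of length $2q$. This is because every itinerary contains the letter $2$.

(c) Each loop has at most one remote crossing. Indeed, for a remote crossing the last $q$ letters of $w2$ form the itinerary of $Y$, and by Lemma \ref{distinct} they determine $Y$.

A loop with a remote crossing in $S$ meets $S$ nowhere else. For a second crossing in $S$ would be equally far from the apex, and so would be remote too.

\smallskip\noindent\emph{Step 2: detours.}
The two ends of a crossing, of flat length $1$, can be covered by discs which avoid the marked points and have bounded overlap as the crossing varies. By (\ref{koebe}), the sum of the squared lengths of all these ends is at most $C$.

The rest of a crossing in $S$ is covered by $O(\log W)$ Whitney discs of $\Sigma$. So its squared length is at most $C\area(S)\log W$. The strips are disjoint, so by (a)
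$$\sum_{I\text{ not remote}}\len(I)^2\le Cq\log W.$$

For a remote crossing $I$, define its \emph{detour} $I^*$ to be its loop with the part $1<\re\zeta<W-1$ of $I$ removed. Put
$$B_S=\area(S)+\sum_{I\subset S\text{ remote}}\len(I^*)^2.$$
By (c), a detour consists of two ends and $2q-1$ crossings which are not remote. Different detours lie on different loops. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sum}
\sum_SB_S\le Cq^2\log W.
\end{equation}

\smallskip\noindent\emph{Step 3: a short curve around the middle.}
Fix $S$. Let $\Sigma_R$ be $\Sigma$ with the two rectangles $\{|\im\zeta|\le R,\ \mathrm{dist}(\zeta,\partial\Sigma)\le R\}$ removed, and put $e(R)=\area\phi_S(\Sigma_R)$. Suppose $8q\le R\le W/9$.

For $h\in[R,2R]$ consider the polygonal path
$$1+ih,\quad h+ih,\quad h-ih,\quad 1-ih,$$
and its mirror image in the core of $\Sigma$. Join their upper ends vertically to the remote crossing nearest to height $h$, and their lower ends to the one nearest to height $-h$. By (b) these four joining segments have flat length at most $2q$. Apply $\phi_S$ and add the two detours, to obtain a closed curve $\Gamma_h$.

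We average squared lengths over $h$. The polygonal paths have flat length at most $8R$, and sweep out disjointly a part of $\Sigma_R\setminus\Sigma_{3R}$. They contribute at most $C(e(R)-e(3R))$. By (\ref{koebe}) the joining segments contribute at most $Cq^2\area(S)/R$. Each detour is used for a set of $h$ of length at most $4q$, so the detours contribute at most $CqB_S/R$. Hence for some $h$,
\begin{equation}\label{short}
\len(\Gamma_h)^2\le C\big(e(R)-e(3R)\big)+Cq^2B_S/R.
\end{equation}

The connected set $\phi_S(\Sigma_{3R})$ contains the apex and is disjoint from $\Gamma_h$. As a cycle, $\Gamma_h$ is the sum of two loops and the image of a closed curve in $\Sigma$ which winds once around $W/2$. The loops have winding number $0$ about $c$ and about the apex. The third curve has winding number $0$ about $c$, and $\pm1$ about the apex. So $\Gamma_h$ separates $\phi_S(\Sigma_{3R})$ from both $c$ and $\infty$.

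If $\Gamma_h$ is short, it lies in a disc of radius $\len(\Gamma_h)$ which misses one of these two antipodal points. That disc must then contain $\phi_S(\Sigma_{3R})$. In all cases, therefore,
$$e(3R)\le C\len(\Gamma_h)^2.$$

\smallskip\noindent\emph{Step 4: iteration.}
Combining this with (\ref{short}), there is an absolute $\theta<1$ such that
$$e(3R)\le\theta\,e(R)+q^2B_S/R.$$
Start from $e(8q)\le B_S$, and iterate until $3R\in(W/9,W/3]$. We find that the image of the middle third has area at most $Cq^2B_SW^{-2\kappa}$, for an absolute $\kappa>0$. Summing over $S$ and using (\ref{sum}) gives the result.
\end{proof}

\subsection{The cusps are discrete and parabolic}

\begin{prop}\label{cusp}
There is an absolute constant $N$ such that, for every admissible $s$,
$$|\ba(s+iq^{-N})-a_s|\le C/q.$$
Moreover $\F_{a_s}$ is discrete, and the cycle of $z_s$ converges to a parabolic cycle avoiding $1$.
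\end{prop}
\begin{proof}
Decreasing $\varepsilon$ widens the cylinder without twisting. Since $a_\mu$ depends only on the Teichm\"uller class of $\mu$, we may perform this deformation by stretching just the middle third at each instant. Use $-\log\varepsilon$ as time. The conjugacies $\Phi_\varepsilon$ are then generated by the vector field \cite{Ah}
$$\dot z=-\frac1\pi\int_\Theta\nu(\xi)\,\frac{z^2-1}{(\xi^2-1)(\xi-z)}\,dA(\xi),\qquad|\nu|\le C.$$

Put $\delta(\varepsilon)=q^2(q\varepsilon)^{\kappa/2}$, so that $\area(\Theta)\le C\delta^2$. For bounded $z$ the kernel has simple poles with bounded residues, and is $O(|\xi|^{-3})$ at infinity. So $|\dot z|\le C\delta$. Taking $z=a$ and integrating,
$$|\ba(s+i\varepsilon)-a_s|\le C\delta(\varepsilon).$$
This gives the first assertion.

The vector field vanishes at each $c\in\{\pm1,\pm2\}$. We may therefore write it with the kernel normalised at $c,-c,\infty$ instead. Split the integral into dyadic annuli about $c$, and apply Proposition \ref{area} at the scale of each annulus. For $|z-c|\le1/2$ this gives
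$$|\dot z|\le C\delta\,|z-c|\log\frac1{|z-c|}.$$
As $\delta$ is integrable in time, $\Phi_\varepsilon(z)$ stays away from $c$ whenever $z\ne c$.

The maps $\Phi_\varepsilon$ are conformal on a fixed neighbourhood of $-1$. By what we have just shown they have a non-constant limit $\Phi$ there. Choose a small disc $B$ in this neighbourhood on which $\pi$ is injective and omits $0,1,v$. Since the fibres are trees, no non-empty alternating word relates two points of $\Phi_\varepsilon(B)$. A relation between points of the open set $\Phi(B)$ at the parameter $a_s$ would persist for small $\varepsilon$. So there is none, and $\F_{a_s}$ is discrete.

The cycle of $z_s$ stays away from $\pm1$ and $\pm2$. So the branches of $\F_a$ along it converge to locally univalent maps. Their composition has a fixed point of multiplier $1$. It is not the identity, because $\F_{a_s}$ is discrete.
\end{proof}

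This proves part (iii) of the Main Theorem.

\subsection{Completing the proof of the Main Theorem: cusps are dense}

\begin{lemma}\label{approach}
Every point of $\partial\K^\circ$ is in the closure of the outer part.
\end{lemma}
\begin{proof}
Since $\partial\K^\circ$ has no isolated points, it is enough to consider $a\in\partial\K^\circ\setminus\{-1,7\}$.

Every neighbourhood of $a$ contains infinitely many accessible boundary points of $\K^\circ\setminus\m$. An access which stays in finitely many triangles lifts to a path in $\H$ tending to one of their ideal vertices. By Lindel\"of's theorem, the bounded function $\ba$ has at most one asymptotic value at each vertex. So every neighbourhood of $a$ meets infinitely many triangles.

There are only finitely many inner triangles of each level. If the lemma failed at $a$, then Lemma \ref{limit} would give $a\in\K$, contradicting Lemma \ref{open}.
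\end{proof}

Let $a\in\partial\K^\circ$, and choose $\xi_n+i\varepsilon_n$ in the strip with $\ba(\xi_n+i\varepsilon_n)\to a$. Then $\varepsilon_n\to0$. The bounded functions $w\mapsto\ba(\xi_n+\varepsilon_nw)$ omit $a$, so by Hurwitz's theorem they converge to $a$ locally uniformly on $\H$. Moving $\xi_n$ by $O(\varepsilon_n)$, we may assume that $[\xi_n-3\varepsilon_n,\xi_n+3\varepsilon_n]\subset[1,3]$. Moreover $\ba(s+i\varepsilon_n)\to a$ uniformly for $|s-\xi_n|\le\varepsilon_n$.

Let $A_n$ be the Euclidean area of the image of $\{1<\re\tau<3,\ \im\tau<2\varepsilon_n\}$. Since $\ba$ is bounded and univalent on the strip, $A_n\to0$.

Fix $n$, and let $q$ be a large prime. There are at least $q\varepsilon_n/2$ admissible fractions $s=p/q$ with $|s-\xi_n|\le\varepsilon_n$. Consider the parts of their rays between heights $h/2$ and $h$, where $h\le\varepsilon_n$. The Whitney discs covering these parts have overlap at most $C(1+qh)$. So the mean length of their images is at most
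$$C\left(A_n\frac{1+qh}{q\varepsilon_n}\right)^{1/2}.$$
Sum over dyadic $h$ between $q^{-N}$ and $\varepsilon_n$, and apply Proposition \ref{cusp}. For at least one of these fractions,
$$|\ba(s+i\varepsilon_n)-a_s|\le C\sqrt{A_n}\left(1+\frac{\log q}{\sqrt{q\varepsilon_n}}\right)+\frac Cq.$$
Taking $q$ large in terms of $n$, and letting $n\to\infty$, we obtain admissible cusps converging to $a$. This proves (iv), and completes the proof of the Main Theorem. \qed

\section{Proof of the Corollary to the Main Theorem}

The connected set $\widehat\C\setminus\K^\circ$ contains $7$ and $\infty$, and $7$ is a limit of points of $\D(4,3)$. So $7\in\partial\K^\circ$, and $\partial\K=\{1\}\cup\partial\K^\circ$. The boundary of the bounded simply connected domain $\K^\circ$ is a continuum. Discrete correspondences are dense in it by (iii) and (iv).

Finally, $\K^*$ omits only countably many points of $\K\setminus\m$. By Lemma \ref{one} it equals $\ba(\H)$, which consists of quasiconformal deformations of a single correspondence. \qed

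\begin{thebibliography}{BLLM}

\bibitem[Ah]{Ah} L. Ahlfors, \emph{Lectures on quasiconformal mappings}, Van Nostrand, 1966.

\bibitem[BC]{BC} S. Bullett, A. Curtis, \emph{A holomorphic correspondence at the boundary of the Klein combination locus}, Ann. Fac. Sci. Toulouse Math. 21 (2012).

\bibitem[BL1]{BL1} S. Bullett, L. Lomonaco, \emph{Mating quadratic maps with the modular group II}, Invent. Math. 220 (2020).

\bibitem[BL2]{BL3} S. Bullett, L. Lomonaco, \emph{Mating quadratic maps with the modular group III: The modular Mandelbrot set}, Adv. Math. (2024), arXiv:2010.04273.

\bibitem[B+]{T} S. Bullett, L. Lomonaco, A. Lobato do Nascimento, P. I. Suarez Navarro, M. Ratis Laude, \emph{Tessellating the discreteness locus for the modular mating family of correspondences}, arXiv:2608.17243.

\bibitem[BLLM]{BLLM} S. Bullett, L. Lomonaco, M. Lyubich, S. Mukherjee, \emph{Mating parabolic rational maps with Hecke groups}, arXiv:2407.14780.

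\bibitem[BP]{BP} S. Bullett, C. Penrose, \emph{Mating quadratic maps with the modular group}, Invent. Math. 115 (1994).

\bibitem[CCHS]{CCHS} R. Canary, M. Culler, S. Hersonsky, P. Shalen, \emph{Approximation by maximal cusps in boundaries of deformation spaces of Kleinian groups}, J. Differential Geom. 64 (2003).

\bibitem[CM]{CM} M. Culler, J. Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).

\bibitem[H]{H} J. H. Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in Topological Methods in Modern Mathematics, Publish or Perish, 1993.

\bibitem[KS]{KS} L. Keen, C. Series, \emph{The Riley slice of Schottky space}, Proc. London Math. Soc. 69 (1994).

\bibitem[Mc]{Mc} C. McMullen, \emph{Cusps are dense}, Ann. of Math. 133 (1991).

\bibitem[PR]{PR} C. L. Petersen, P. Roesch, \emph{The parabolic Mandelbrot set}, arXiv:2107.09407.

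\end{thebibliography}
\end{document}
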